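# Large deviations for the random assignment problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C_n$ be the minimal cost of a perfect matching in the complete bipartite graph $K_{n,n}$ with independent and identically distributed edge costs. We prove a Large Deviation Principle (LDP) at speed $n$ for $C_n$, for a general class of cost distributions and with no moment assumption. For exponential costs, the optimal dual variables turn $C_n$ into a weighted empirical mean whose weights are carried by a random Dyck path. In general, we split these variables into a bulk and $o(n)$ outliers. The rate function is the inf-convolution of a universal bulk term and of the subadditive envelope of $-\log\mathbb P(c_{11}>t)$. It equals the rate function for exponential costs if and only if $\mathbb P(c_{11}>t)\le e^{-t}$ for all $t$. Otherwise outliers change the upper tail, and convexity may fail.

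*Math. Subj. Class.:* Primary 60F10, Secondary 60C05, 90C27.

## 1. Introduction

### The model

Let $(c_{ij})_{1\le i,j\le n}$ be i.i.d. nonnegative random variables. The optimal assignment cost is
$$C_n=\min_\sigma\sum_{j=1}^n c_{\sigma(j)j},$$
where $\sigma$ runs over the permutations of $\{1,\dots,n\}$. We make a single assumption.

**Assumption A-1.** *There is $L\in(0,\infty]$ such that $c_{11}$ has a bounded density $f$ which is continuous and positive on $[0,L)$ and vanishes elsewhere. Moreover $f(0)=1$.*

The last condition only fixes the unit of cost. Set
$$\bar F(t)=\mathbb P(c_{11}>t),\qquad \varphi=-\log\bar F .$$
On $[0,L)$ the function $\varphi'=f/\bar F$ is continuous and positive, $\varphi'(0)=1$, and $\varphi(t)\to\infty$ as $t\uparrow L$.

The cost $C_n$ converges to $\pi^2/6$, and it can leave this value in two ways. The entries of order $1/n$ may behave atypically as a group. Or all the entries of one column may exceed $t$, an event of probability $e^{-n\varphi(t)}$ which adds about $t$ to the cost. Both mechanisms act at speed $n$, but only the second sees the whole distribution of $c_{11}$.

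### Motivations and related work

The limit $\pi^2/6$ was predicted by Mézard and Parisi [9] and proved by Aldous [1]. For exponential costs, Linusson and Wästlund [6] and Nair, Prabhakar and Sharma [11] showed that $\mathbb EC_n=\sum_{k\le n}k^{-2}$, and Wästlund [16] found the variance. Concentration inequalities are due to Talagrand [15] and to Frieze and Sorkin [4]. More recently, Wästlund [17] showed how to compute the moment generating function for exponential costs, and Mordant [10] proved a central limit theorem. These two preprints are quoted from memory, and no proof below depends on them.

Large deviations of random matchings were studied with the non-rigorous replica and cavity methods by Malatesta, Parisi and Sicuro [8]. We know of no earlier proof of a LDP for $C_n$, nor of a description of how its rate function depends on the law of the costs.

Our method comes from the work of Maïda, Najim and Péché [7] on weighted empirical means, which builds on Bercu, Gamboa and Rouault [2] and Najim [12]. They set aside $o(n)$ outlying terms, whose deviations are governed by the tail of a single variable, and combine them with the bulk by inf-convolution. We apply this idea to the dual variables of the assignment problem.

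The change of variables to shortest-path dual variables, and the use of their nested neighbourhoods, are ideas we recall from [10]. The tree count below is Pitman's [13]. We therefore claim no novelty for Section 2, although we prove it in full.

### Presentation of the results

Let $\mathcal G$ be the set of $1$-Lipschitz functions $\gamma:[0,2]\to[0,\infty)$ with $\gamma(0)=\gamma(2)=0$. It is convex, and compact for the uniform norm $\|\cdot\|$. Put
$$\kappa(v)=\tfrac{1+v}2\log\tfrac{1+v}2+\tfrac{1-v}2\log\tfrac{1-v}2,\qquad w_\gamma(s)=\frac{4\gamma(s)}{(s+\gamma(s))(2-s+\gamma(s))}\in[0,1],$$
and define
$$\mathcal S(\gamma)=1+\int_0^2\Big(\kappa(\gamma')-\tfrac12\log\gamma+\log\frac{2-s+\gamma}{2}\Big)ds,$$
$$\Gamma_\gamma(\lambda)=-\int_0^2\log(1-\lambda w_\gamma)\,ds\quad(\lambda<1),\qquad \Gamma_\gamma^*(x)=\sup_{\lambda<1}\{\lambda x-\Gamma_\gamma(\lambda)\}.$$
The bulk and the outliers have the respective costs
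$$I(x)=\inf_{\gamma\in\mathcal G}\{\mathcal S(\gamma)+\Gamma^*_\gamma(x)\},$$
$$J(y)=\inf\Big\{\sum_{l=1}^K\varphi(y_l):\ K\ge1,\ y_l\in[0,L),\ \sum_{l=1}^Ky_l=y\Big\}.$$
Our main result, Theorem 4.1, is that $C_n$ satisfies the LDP with good rate function
$$I_F(x)=\inf_{y\ge0}\{I(x-y)+J(y)\}.\tag{1.1}$$
Two cases arise (Theorem 5.2).

*The case where $\bar F(t)\le e^{-t}$ for all $t$.* Then $I_F=I$. This covers exponential and uniform costs. The condition plays the part of the sharp sub-Gaussian condition of Guionnet and Husson [5] for Wigner matrices.

*The case where $\bar F(t)>e^{-t}$ for some $t$.* Then $I_F=I$ up to a threshold strictly larger than $\pi^2/6$, but $I_F(x)<I(x)$ for all large $x$.

### Outline of the article

Section 2 gives the law of the dual variables. Section 3 treats the bulk in the exponential model. Section 4 separates the outliers and proves the LDP for general costs. Section 5 studies the rate function, and Section 6 gives examples. A counting lemma is proved in the Appendix.

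## 2. The optimal cost as a weighted empirical mean

### 2.1. Notations

A Dyck path is a sequence $\omega=(z_0,\dots,z_{2n})$ of nonnegative integers with steps $\pm1$ and $z_0=z_{2n}=0$. Among its first $k$ steps, $p_k=(k+z_k)/2$ go up and $q_k=(k-z_k)/2$ go down. For $1\le k<2n$, set
$$\beta_k=p_k(n-q_k),\qquad w_k=nz_k/\beta_k .$$
We shall use that
$$p_k\ge k/2,\qquad n-q_k\ge(2n-k)/2,\qquad 0\le w_k\le1. \tag{2.1}$$
The last bound follows from $\beta_k-nz_k=q_k(n-p_k)$.

Let $d_l$ be the number of up steps before the $l$-th down step. This step starts at height $h_l=d_l-l+1\ge1$. Define
$$\mathsf p_n(\omega)=\frac{n!\,\prod_{l=1}^nh_l}{\prod_{k=0}^{2n-1}(n-q_k)}.\tag{2.2}$$

The vertices of $K_{n,n}$ are called rows and columns. For a column $r$, let $\mathcal T_r$ be the set of spanning trees in which $r$ has degree one and every other column has degree two.

### 2.2. The law of the potentials

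Let $\sigma$ be optimal, and let $r$ be a uniform column independent of the costs. Give the arc $j\to j'$ between two columns the weight $c_{\sigma(j)j}-c_{\sigma(j)j'}$. By optimality, no cycle has positive weight. Let $b_j$ be the largest weight of a path from $r$ to $j$, and put $a_{\sigma(j)}=b_j+c_{\sigma(j)j}$. These *potentials* satisfy $b_r=0$ and
$$c_{ij}\ge a_i-b_j\quad\text{for all }i,j,\tag{2.3}$$
with equality on the optimal matching.

Order the $2n$ potentials as $t_1>\dots>t_{2n}$; the next proof shows that ties have probability zero. Let $g_k=t_k-t_{k+1}$ be the gaps. Let the $k$-th step of $\omega$ go up if $t_k$ belongs to a row, and down otherwise. Every column lies below its matched row, so $\omega$ is a Dyck path. Counting the contribution of each gap gives
$$C_n=\sum_ia_i-\sum_jb_j=\sum_kz_kg_k,\qquad \sum_{i,j}(a_i-b_j)_+=\sum_k\beta_kg_k.\tag{2.4}$$

**Proposition 2.1.** *The pair $(\omega,g)$ has density $(n!)^2\rho$ with respect to counting measure times Lebesgue measure, where*
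$$\rho=\frac1n\sum_r\sum_{T\in\mathcal T_r}\ \prod_{(i,j)\in T}f(a_i-b_j)\prod_{(i,j)\notin T}\bar F(a_i-b_j)$$
*and $(a,b)$ is any family of potentials with path $\omega$ and gaps $g$.*

*Proof.* Call an edge tight if equality holds in (2.3). Almost surely no cycle of $K_{n,n}$ has a vanishing alternating sum of costs, so the tight edges form a forest. Optimal paths connect every vertex to $r$ through tight edges, so this forest is a spanning tree $T$. It contains the $n$ matching edges and at least one further edge at each column other than $r$. Since it has $2n-1$ edges, $T\in\mathcal T_r$.

Conversely, fix $T\in\mathcal T_r$. Let $(a,b)$ solve $a_i-b_j=c_{ij}$ on $T$ with $b_r=0$, and suppose that $c_{ij}>a_i-b_j$ off $T$. Root $T$ at $r$. Each column has exactly one child, which defines a perfect matching $\sigma$. It is the only perfect matching in $T$, so the inequalities make it the unique optimum. The arc $j\to j'$ has weight at most $b_{j'}-b_j$, with equality along $T$. Hence $(a,b)$ are the potentials and $T$ is the tight tree.

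The linear map from $(c_e)_{e\in T}$ to $(a,(b_j)_{j\ne r})$ has determinant $\pm1$. Integrating out the costs off $T$ shows that the potentials, modulo translation, have density $\rho$. Each ordering of the potentials is mapped to the gaps with determinant $\pm1$, and each path comes from $(n!)^2$ orderings. ∎

### 2.3. The case of exponential costs

Only trees contained in the graph $G=\{(i,j):a_i>b_j\}$ contribute to $\rho$. Let $N(\omega)$ be the average over $r$ of the number of such trees in $\mathcal T_r$.

**Lemma 2.2.** *The graph $G$ has $\prod_lh_l$ perfect matchings. Moreover*
$$N(\omega)=n^{-2}\prod_{l=1}^nd_lh_l,\qquad (n!)^2N(\omega)=\mathsf p_n(\omega)\prod_{k=1}^{2n-1}\beta_k .$$

*Proof.* Number the columns by decreasing potential. Their neighbourhoods in $G$ are nested, with sizes $d_1\le\dots\le d_n=n$. Matching them in this order leaves $h_l$ choices for column $l$, which proves the first claim.

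A tree of $\mathcal T_r$ consists of one neighbour of $r$ and a pair of neighbours of every other column, such that the pairs form a spanning tree on the rows. Mark one row as a root, which multiplies the count by $n$, and orient the pairs away from it. Insert the oriented pairs in the order of the columns, so that a rooted forest is present at each stage.

Suppose the $e$-th inserted column has $d$ neighbours. They contain all earlier pairs, and so form $d-e+1$ rooted components. There are $d$ choices for the tail of the new pair. The head must be the root of another component, which gives $d-e$ choices. For column $l$, the number $d-e$ is $h_l-1$ if $l<r$ and $h_l$ if $l>r$. Therefore
$$n^2N(\omega)=\prod_ld_l\ \sum_r\prod_{l<r}(h_l-1)\prod_{l>r}h_l=\prod_ld_l\,\Big(\prod_lh_l-\prod_l(h_l-1)\Big).$$
The last product vanishes because $h_n=1$. The final identity follows from
$$\prod_{k=1}^{2n-1}p_k=\frac{n!}{n}\prod_ld_l,\qquad \prod_{k=1}^{2n-1}(n-q_k)=\frac1n\prod_{k=0}^{2n-1}(n-q_k).\qquad∎$$

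Write $\mathbb P_0$ for the model with $f(t)=e^{-t}$. By (2.4), its density is given by $\rho=N(\omega)\exp(-\sum_k\beta_kg_k)$. Lemma 2.2 then yields the following.

**Proposition 2.3.** *Under $\mathbb P_0$, the path $\omega$ has law $\mathsf p_n$. The variables $E_k=\beta_kg_k$ are i.i.d. standard exponential and independent of $\omega$, and*
$$C_n=\frac1n\sum_{k=1}^{2n-1}w_kE_k .$$

*Remark 2.1.* For $n=2$, the cost is $(E_1+E_2+E_3)/2$ or $(E_1+E_3)/2$, each with probability $1/2$. Its mean is $5/4$ and its variance is $11/16$, in agreement with [6, 11, 16].

*Remark 2.2.* Given $\omega$, this is a weighted mean of the type considered in [7]. We need estimates that are uniform in $\omega$ and that transfer to other cost distributions, so we prove them directly.

## 3. The large deviations of the bulk

### 3.1. The path

Let $\gamma_\omega\in\mathcal G$ be the linear interpolation of $k/n\mapsto z_k/n$. Then $w_k=w_{\gamma_\omega}(k/n)$.

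**Lemma 3.1.** *Let $\gamma\in\mathcal G$.*

*(a) We have*
$$\lim_{\delta\to0}\limsup_n\frac1n\log\mathsf p_n(\|\gamma_\omega-\gamma\|<\delta)\le-\mathcal S(\gamma).$$

*(b) For every $\delta>0$ and every integer $K\ge0$,*
$$\liminf_n\frac1n\log\mathsf p_n\big(\|\gamma_\omega-\gamma\|<\delta,\ \omega\text{ ends with }K\text{ down steps}\big)\ge-\mathcal S(\gamma).$$

The proof is given in Appendix A. Part (b) implies $\mathcal S\ge0$.

The functional $\mathcal S$ is lower semicontinuous, by convexity of $\kappa$, Fatou's lemma and dominated convergence. The map $(\gamma,x)\mapsto\Gamma^*_\gamma(x)$ is a supremum of continuous functions. Since $\mathcal G$ is compact, $I$ is lower semicontinuous and the infimum defining it is attained.

If $\mathcal S(\gamma)<\infty$, then $w_\gamma>0$ almost everywhere. In that case $\Gamma'_\gamma$ is continuous and increasing on $(-\infty,1)$, tends to $0$ at $-\infty$, and $\Gamma_\gamma^*=\infty$ on $(-\infty,0]$. Thus $I=\infty$ on $(-\infty,0]$.

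The function $4z/((s+z)(2-s+z))$ is uniformly continuous away from $s=0$ and $s=2$. Hence, for every continuous $\psi$ on $[0,1]$,
$$\lim_{\delta\to0}\limsup_n\sup_{\|\gamma_\omega-\gamma\|<\delta}\Big|\frac1n\sum_k\psi(w_k)-\int_0^2\psi(w_\gamma)\,ds\Big|=0.\tag{3.1}$$
This remains true if $o(n)$ terms are deleted from the sum.

### 3.2. The partial mean

From now on, $m=\lfloor n^{1/3}\rfloor$ and
$$B_n=\frac1n\sum_{k=m}^{2n-m}w_kE_k .$$

**Proposition 3.2.** *For every compact set $H\subset\mathbb R$,*
$$\limsup_n\frac1n\log\mathbb P_0(B_n\in H)\le-\inf_HI.$$

*Proof.* Fix $\gamma$, $x$ and $\lambda<1$. The exponential Markov inequality gives
$$\mathbb P_0(|B_n-x|<\delta\mid\omega)\le e^{-n\lambda x+n|\lambda|\delta}\prod_{k=m}^{2n-m}(1-\lambda w_k)^{-1}.$$
Apply (3.1) and Lemma 3.1(a), then optimize over $\lambda$. This yields
$$\lim_{\delta\to0}\limsup_n\frac1n\log\mathbb P_0\big(\|\gamma_\omega-\gamma\|<\delta,\ |B_n-x|<\delta\big)\le-\mathcal S(\gamma)-\Gamma_\gamma^*(x).$$
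A finite cover of the compact set $\mathcal G\times H$ completes the proof. ∎

The lower bound keeps the last $K$ gaps free, so that outliers can be placed there later.

**Proposition 3.3.** *Let $\mathcal S(\gamma)<\infty$, $\lambda<1$, $u=\Gamma_\gamma'(\lambda)$ and $A=3/(1-\lambda_+)$. For $\delta>0$ and $K\ge0$, let $\mathcal U_n$ be the event that $\omega$ ends with $K$ down steps and*
$$\Big|\sum z_kg_k-u\Big|<\delta,\qquad\sum\beta_kg_k\le An,\qquad\sum g_k\le\delta,$$
*where the sums run over $1\le k<2n-K$. Then*
$$\liminf_n\frac1n\log\mathbb P_0(\mathcal U_n)\ge-\mathcal S(\gamma)-\Gamma_\gamma^*(u).$$

*Proof.* Fix $\delta_1\in(0,\delta)$. By (3.1), there is a ball around $\gamma$ on which, for large $n$,
$$\Big|\frac1n\sum\frac{w_k}{1-\lambda w_k}-u\Big|<\frac{\delta_1}2,\qquad\Big|\frac1n\sum\log(1-\lambda w_k)+\Gamma_\gamma(\lambda)\Big|<\delta_1 .$$
Given $\omega$ in this ball, let $\mathbb Q$ make the $E_k$, $k<2n-K$, independent and exponential with rates $1-\lambda w_k\ge1-\lambda_+$.

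Under $\mathbb Q$, the sums $\sum z_kg_k$ and $\frac1n\sum\beta_kg_k$ have variance $O(1/n)$. The first has mean within $\delta_1/2$ of $u$, and the second has mean at most $2A/3$. By (2.1), $\sum g_k$ has mean $O(n^{-1}\log n)$. So the three inequalities, with $\delta_1$ in place of $\delta$, hold with $\mathbb Q$-probability tending to one, uniformly in $\omega$. When they hold,
$$\frac{d\mathbb P_0(\cdot\mid\omega)}{d\mathbb Q}=e^{-n\lambda\sum z_kg_k}\prod(1-\lambda w_k)^{-1}\ge e^{-n(\lambda u-\Gamma_\gamma(\lambda))-n(|\lambda|+1)\delta_1}.$$
Now $\lambda u-\Gamma_\gamma(\lambda)=\Gamma_\gamma^*(u)$. Sum over $\omega$ using Lemma 3.1(b), and let $\delta_1\to0$. ∎

## 4. The LDP for the optimal cost

### 4.1. The main result

**Theorem 4.1.** *Under (A-1), $C_n$ satisfies the LDP at speed $n$ with the good rate function $I_F$ given by (1.1). That is, for every Borel set $H\subset\mathbb R$,*
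$$-\inf_{\mathrm{int}\,H}I_F\le\liminf_n\frac1n\log\mathbb P(C_n\in H)\le\limsup_n\frac1n\log\mathbb P(C_n\in H)\le-\inf_{\bar H}I_F .$$

We first record the properties of $J$.

**Lemma 4.2.** *The function $J$ is nondecreasing and subadditive, and $J(y)\le y$. In particular it is $1$-Lipschitz. Moreover $J(y)\to\infty$ as $y\to\infty$, and there is $\mu>0$ such that $J(y)\ge\mu y$ on $[0,1]$.*

*Proof.* Scaling down the $y_l$ gives monotonicity, and concatenating two families gives subadditivity. Also $J(y)\le K\varphi(y/K)\to y$ as $K\to\infty$. Finally, for $0<R<L$, either some $y_l$ exceeds $R$ or none does. Hence
$$J(y)\ge\min\Big\{\varphi(R),\ y\min_{[0,R]}\varphi'\Big\},$$
which gives the last two claims. ∎

### 4.2. The decomposition $C_n=\tilde C_n+\pi_n$

Write
$$\tilde C_n=\sum_{k=m}^{2n-m}z_kg_k,\qquad\pi_n=C_n-\tilde C_n .$$
The window $W=[t_{2n-m+1},t_m]$ contains all the potentials except $2m-2$ outliers. Define the excesses of the rows and of the columns by
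$$\xi_i=(a_i-t_m)_+,\qquad\xi'_j=(t_{2n-m+1}-b_j)_+ .$$
Use $z_k\le p_k$ for $k<m$ and $z_k\le n-q_k$ for $k>2n-m$. This gives
$$\pi_n\le\sum_i\xi_i+\sum_j\xi'_j.\tag{4.1}$$

Fix $\eta\in(0,1/4]$, and choose $\delta\in(0,L/3)$ such that
$$|\varphi'-1|\le\eta\quad\text{on }[0,3\delta].\tag{4.2}$$
Call a row or a column *large* if its excess is greater than $\delta$. For $R\in(0,L)$ and $K\ge1$, let $\mathcal A$ be the event that:

- the window $W$ has length at most $\delta$;
- all excesses are at most $R$;
- at most $K$ rows and at most $K$ columns are large.

**Lemma 4.3.** *We have*
$$\limsup_n\frac1n\log\mathbb P(\mathcal A^c)\le\log2-\tfrac12\min\{\varphi(R),K\varphi(\delta/2)\}.$$

*Proof.* Let $\mathcal B(k,t)$ be the event that the cost matrix or its transpose has a $k\times\lceil n/2\rceil$ submatrix with all entries above $t$. A union bound gives
$$\mathbb P(\mathcal B(k,t))\le2n^k2^ne^{-kn\varphi(t)/2}.$$
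At least $n-2m$ rows and $n-2m$ columns have their potential in $W$. By (2.3), for large $n$, an excess above $R$ implies $\mathcal B(1,R)$. In the same way, more than $K$ large rows or large columns imply $\mathcal B(K,\delta)$.

Suppose that $W$ is longer than $\delta$. Then $t_m-t_n$ or $t_n-t_{2n-m+1}$ exceeds $\delta/2$. In the first case, (2.1) provides $m/2$ rows at or above $t_m$ and $n/2$ columns below $t_n$. So $\mathcal B(K,\delta/2)$ occurs once $m\ge2K$. The second case is symmetric. ∎

The next proposition shows that bulk and outliers decouple at the exponential scale.

**Proposition 4.4.** *For every Borel set $H$ and every $y\ge0$,*
$$\mathbb P(\mathcal A,\ \tilde C_n\in H,\ \pi_n\ge y)\le e^{o(n)}\Big(\frac{1+\eta}{1-2\eta}\Big)^{2n}e^{-(n-2m)J(y)}\,\mathbb P_0\big(B_n\in(1-2\eta)H\big),$$
*where $o(n)$ does not depend on $H$ or $y$.*

*Proof.* We bound $\rho$ on $\mathcal A$.

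*Step 1: one edge.* Let $\bar a_i,\bar b_j$ be the nearest points of $W$ to $a_i,b_j$. Put
$$D_{ij}=a_i-b_j,\qquad\Delta_{ij}=(\bar a_i-\bar b_j)_+\le\delta .$$
Then $\Delta_{ij}\le(D_{ij})_+\le\xi_i+\Delta_{ij}+\xi'_j$. Call the edge $(i,j)$ *ordinary* if neither endpoint is large, and define
$$e_{ij}=(1-\eta)\Delta_{ij}1_{\{(i,j)\text{ ordinary}\}}+\varphi(\xi_i)1_{\{b_j\in W\}}+\varphi(\xi'_j)1_{\{a_i\in W\}} .$$
We claim that $\bar F(D_{ij})\le e^{-e_{ij}}$. There are three cases.

- If $\xi_i>0$ and $b_j\in W$, the third term vanishes and $D_{ij}=\xi_i+\Delta_{ij}$. The claim follows from (4.2) if $\xi_i\le\delta$, and from monotonicity of $\varphi$ otherwise.
- The case where $\xi'_j>0$ and $a_i\in W$ is symmetric.
- Otherwise only the first term remains, and $\varphi((D_{ij})_+)\ge\varphi(\Delta_{ij})\ge(1-\eta)\Delta_{ij}$.

An ordinary edge has $D_{ij}\le3\delta$, so $f(D_{ij})\le(1+\eta)\bar F(D_{ij})$. Any other edge has $e_{ij}\le\varphi(R)$. Hence
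$$f(D_{ij})\le\chi_{ij}\,e^{-e_{ij}}\,1_{\{(i,j)\in G\}},$$
where $\chi_{ij}=1+\eta$ on ordinary edges and $\chi_{ij}=M:=2+\|f\|_\infty e^{\varphi(R)}$ on the others.

*Step 2: the exponent.* For $m\le k\le2n-m$, the gap $g_k$ contributes to $\Delta_{ij}$ for at least $(p_k-K)(n-q_k-K)$ ordinary edges. This number is $(1-o(1))\beta_k$ uniformly in $k$, since $p_k$ and $n-q_k$ are at least $m/2$. By (4.1) and Lemma 4.2,
$$\sum_i\varphi(\xi_i)+\sum_j\varphi(\xi'_j)\ge J(\pi_n).$$
So for large $n$,
$$\sum_{i,j}e_{ij}\ge(1-2\eta)\sum_{k=m}^{2n-m}\beta_kg_k+(n-2m)J(\pi_n).$$

*Step 3: the trees.* A tree of $\mathcal T_r$ is determined by its perfect matching and by the parent of each column other than $r$. Each matching has $\chi$-weight at most $(1+\eta)^nM^{2K}$.

The possible parents of column $l$ have total weight at most $Md_l$ if that column is large, and at most $(1+\eta)d_l+KM$ otherwise. Since $d_l\ge l$, we have $\prod_l(1+KM/d_l)\le(en)^{KM}$. By Lemma 2.2,
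$$\frac1n\sum_r\sum_{T\in\mathcal T_r,\,T\subset G}\ \prod_{(i,j)\in T}\chi_{ij}\le(1+\eta)^{2n}M^{3K}(en)^{KM}\,n^2N(\omega).$$

*Step 4: integration.* On $\mathcal A\cap\{\pi_n\ge y\}$, the density of $(\omega,g)$ is therefore at most
$$e^{o(n)}(1+\eta)^{2n}e^{-(n-2m)J(y)}\,\mathsf p_n(\omega)\prod_{k=1}^{2n-1}\beta_k\ \exp\Big(-(1-2\eta)\sum_{k=m}^{2n-m}\beta_kg_k\Big).$$
The $2m-2$ outer gaps lie in $[0,R]$, because $t_1$ belongs to a row and $t_{2n}$ to a column. Integrating them, together with their factors $\beta_k\le n^2$, contributes at most $(Rn^2)^{2m-2}=e^{o(n)}$. For the other gaps, substitute $E_k=(1-2\eta)\beta_kg_k$. This turns $\tilde C_n$ into $B_n/(1-2\eta)$ and proves the proposition. ∎

### 4.3. Proof of Theorem 4.1

We prove exponential tightness and matching bounds for small balls. By [3, Theorem 4.1.11 and Lemma 1.2.18], these imply the LDP and the goodness of the rate function. For each $\eta$, Lemma 4.3 allows us to make the exponential rate of $\mathbb P(\mathcal A^c)$ as negative as we wish, by taking $R$ close to $L$ and $K$ large.

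*Exponential tightness.* If $C_n>2x$, then $\pi_n>x$ or $\tilde C_n>x$. Since $w_k\le1$, we have $\mathbb P_0(B_n>x/2)\le4^ne^{-nx/4}$. Proposition 4.4 with $\eta=1/4$ gives
$$\mathbb P(\mathcal A,\ C_n>2x)\le e^{o(n)}(5/2)^{2n}\big(e^{-(n-2m)J(x)}+4^ne^{-nx/4}\big).$$
We conclude because $J(x)\to\infty$.

*Upper bound.* Only $x\ge0$ needs to be considered. Take $\eta=\varepsilon\le1/4$. On $\{|C_n-x|<\varepsilon\}$, there is $y\in\varepsilon\mathbb Z\cap[0,x+\varepsilon]$ such that $\pi_n\ge y$ and $|\tilde C_n+y-x|\le2\varepsilon$. There are finitely many such $y$. Propositions 4.4 and 3.2 give
$$\limsup_n\frac1n\log\mathbb P(|C_n-x|<\varepsilon)\le2\log\frac{1+\varepsilon}{1-2\varepsilon}-\inf\{I(u)+J(y)\},$$
where the infimum runs over $0\le y\le x+\varepsilon$ and $|u/(1-2\varepsilon)+y-x|\le2\varepsilon$. By compactness and lower semicontinuity, the upper limit of the right-hand side as $\varepsilon\to0$ is at most $-I_F(x)$.

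*Lower bound.* Suppose that $I_F(x)<\infty$, and let $\varepsilon>0$. Choose $\gamma$, $u>0$ and $y\ge0$ such that $u+y=x$ and
$$I_F(x)=\mathcal S(\gamma)+\Gamma_\gamma^*(u)+J(y).$$

If $u$ is not in the range of $\Gamma'_\gamma$, then $u>u_\lambda:=\Gamma_\gamma'(\lambda)$ for all $\lambda<1$. We then transfer the difference to the outliers. Indeed,
$$\Gamma_\gamma^*(u_\lambda)\le\Gamma_\gamma^*(u)-\lambda(u-u_\lambda),\qquad J(y+u-u_\lambda)\le J(y)+u-u_\lambda ,$$
so the total cost increases by at most $(1-\lambda)u$, which is small for $\lambda$ close to $1$.

In all cases, we can therefore find $\lambda<1$, $K\ge0$ and $0<y_1\le\dots\le y_K<L$ such that, with $u=\Gamma'_\gamma(\lambda)$,
$$u+\sum_ly_l=x,\qquad\mathcal S(\gamma)+\Gamma_\gamma^*(u)+\sum_l\varphi(y_l)\le I_F(x)+\varepsilon.\tag{4.3}$$
Set $y_0=0$. Given $\eta$, take $\delta$ small enough that (4.2) holds and $y_K+2\delta<L$. Let $\mathcal V_n$ be the intersection of the event $\mathcal U_n$ of Proposition 3.3 with
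$$0<g_{2n-K+l-1}-(y_l-y_{l-1})<\delta/K\qquad(1\le l\le K).$$

On $\mathcal V_n$, all the rows and $n-K$ columns lie in the interval $[t_{2n-K},t_1]$, whose length is at most $\delta$. The $l$-th remaining column lies below $t_{2n-K}$, at a distance between $y_l$ and $y_l+\delta$. By (2.4),
$$|C_n-x|\le(K+1)\delta .$$

We now bound $\rho$ from below on $\mathcal V_n$. Let $(i,j)\in G$ and $D=a_i-b_j$.

- If $j$ is one of the first $n-K$ columns, then $\bar F(D)\ge e^{-(1+\eta)D}$ and $f(D)\ge(1-\eta)\bar F(D)$. The sum of these $D$ is at most $\sum_{k<2n-K}\beta_kg_k\le An$.
- If $j$ is the $l$-th remaining column, then $\bar F(D)\ge e^{-\varphi(y_l+2\delta)}$ and $f(D)\ge\nu\bar F(D)$, where $\nu=\min_{[0,y_K+2\delta]}\varphi'\in(0,1]$.

Columns have degree at most two in the trees of $\mathcal T_r$. So each tree has at most $2K$ edges of the second kind, and
$$\rho\ge N(\omega)\,\nu^{2K}(1-\eta)^{2n}\exp\Big(-\eta An-n\sum_l\varphi(y_l+2\delta)-\sum_{k<2n-K}\beta_kg_k\Big).$$
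Use Lemma 2.2 and integrate. The last $K$ gaps contribute at least a positive constant, and the other variables contribute $\mathbb P_0(\mathcal U_n)$. Proposition 3.3 gives
$$\liminf_n\frac1n\log\mathbb P(\mathcal V_n)\ge2\log(1-\eta)-\eta A-\sum_l\varphi(y_l+2\delta)-\mathcal S(\gamma)-\Gamma_\gamma^*(u).$$
Let $\delta\to0$, then $\eta\to0$, and use (4.3). Every neighbourhood $O$ of $x$ then satisfies
$$\liminf_n\frac1n\log\mathbb P(C_n\in O)\ge-I_F(x)-\varepsilon.$$
As $\varepsilon$ is arbitrary, Theorem 4.1 is proved. ∎

## 5. More insight on the rate function

Write $x_*=\pi^2/6$. Since $\lambda<1$ in the definition of $\Gamma^*_\gamma$,
$$I(x+y)\le I(x)+y\qquad(y\ge0).\tag{5.1}$$
For exponential costs $J(y)=y$, so (5.1) shows that their rate function is $I$ itself.

**Proposition 5.1.** *The function $I$ has the following properties.*

1. *It is finite exactly on $(0,\infty)$ and vanishes only at $x_*$.*
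2. *It is nonincreasing on $(0,x_*]$. It is nondecreasing and convex on $[x_*,\infty)$, with right derivative zero at $x_*$.*
3. *For $x\ge2$, we have $0\le I(x)-\big(x-2-2\log(x/2)\big)\le1$.*

*Proof.* The tent $\tau(s)=\min(s,2-s)$ has $\mathcal S(\tau)=1$ and $w_\tau=1$. Hence $I(x)\le x-1-2\log(x/2)$ for all $x>0$. On the other hand, $\mathcal S\ge0$ and $w_\gamma\le1$ give
$$I(x)\ge\lambda x+2\log(1-\lambda)\qquad(0\le\lambda<1).\tag{5.2}$$
Taking $\lambda=1-2/x$ proves (3). The finiteness in (1) also follows.

On $(0,2-s]$, the function $z\mapsto-\frac12\log z+\log(2-s+z)$ has second derivative at least $1/(4z^2)$. So $\mathcal S$ is strictly convex on its domain. Define $\gamma_0$ parametrically by
$$s=2-(2+t)e^{-t},\qquad\gamma_0=te^{-t}\qquad(t\ge0).$$
Then $ds=(1+t)e^{-t}dt$, $\gamma_0'=(1-t)/(1+t)$ and $(2-s+\gamma_0)/2=(1+t)e^{-t}$. Add $\frac12\int\gamma_0'\log\gamma_0\,ds=0$ to the integral defining $\mathcal S$. The logarithms cancel, and we obtain
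$$\mathcal S(\gamma_0)=1-\int_0^\infty te^{-t}dt=0,\qquad\Gamma'_{\gamma_0}(0)=\int_0^\infty\frac{t\,dt}{e^t-1}=x_* .$$
So $\gamma_0$ is the only zero of $\mathcal S$. Since $\Gamma^*_\gamma$ vanishes only at $\Gamma_\gamma'(0)$, this proves (1).

Let $x'$ lie between $x>0$ and $x_*$, and let $\gamma$ be optimal for $I(x)$. If $x'$ lies between $x$ and $\Gamma'_\gamma(0)$, then $\Gamma_\gamma^*(x')\le\Gamma_\gamma^*(x)$. Otherwise $x'$ lies between $\Gamma'_\gamma(0)$ and $x_*$. Some $\gamma_1$ on the segment $[\gamma,\gamma_0]$ then has $\Gamma'_{\gamma_1}(0)=x'$, and $\mathcal S(\gamma_1)\le\mathcal S(\gamma)$ by convexity. In both cases $I(x')\le I(x)$, which proves monotonicity.

Monotonicity and (5.1) make $I$ continuous on $[x_*,\infty)$. There, Theorem 4.1 gives
$$I(x)=-\lim_n\frac1n\log\mathbb P_0(C_n\ge x).$$
The cost $C_n$ is a concave function of the matrix. Therefore $1_{\{C_n\ge x\}}$ times the exponential density of the matrix is jointly log-concave in the matrix and $x$. By Prékopa's theorem [14], marginals of log-concave functions are log-concave. Hence $\log\mathbb P_0(C_n\ge x)$ is concave in $x$, and $I$ is convex on $[x_*,\infty)$.

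Finally, $I\le\Gamma^*_{\gamma_0}$, and $\Gamma^*_{\gamma_0}(x)=O((x-x_*)^2)$ near $x_*$ because $\Gamma''_{\gamma_0}(0)>0$. ∎

**Theorem 5.2.** *Assume (A-1), and let $\theta=\inf_{0<t<L}\varphi(t)/t\in[0,1]$.*

1. *There is $x_F>\pi^2/6$ such that $I_F=I$ on $(-\infty,x_F]$.*
2. *$I_F(x)/x\to\theta$ as $x\to\infty$.*
3. *$I_F=I$ everywhere if and only if $\mathbb P(c_{11}>t)\le e^{-t}$ for all $t\ge0$.*

*Proof.* (1) Taking $y=0$ in (1.1) gives $I_F\le I$. For $x\le x_*$, equality follows from the monotonicity of $I$.

Take $\mu$ from Lemma 4.2. By Proposition 5.1, there is $x_F\in(x_*,x_*+1]$ such that $I$ has slope at most $\mu$ on $[x_*,x_F]$. Let $x$ belong to this interval. If $y\le x-x_*$, then
$$I(x)\le I(x-y)+\mu y\le I(x-y)+J(y).$$
If $y>x-x_*$, then $J(y)\ge\mu(x-x_*)\ge I(x)$. Hence $I_F(x)=I(x)$.

(2) For $x\ge x_*$ and $0<t<L$, we have $I_F(x)\le J(x-x_*)\le\lceil x/t\rceil\varphi(t)$. Conversely, $J(y)\ge\theta y$ and (5.2) give $I_F(x)\ge\lambda x+2\log(1-\lambda)$ whenever $0\le\lambda<\theta$. For $\theta=0$, use $I_F\ge0$.

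(3) The tail condition means that $\theta=1$. In that case $J(y)=y$, and $I_F=I$ by (5.1). If $\theta<1$, then $I_F\ne I$ by (2), since $I(x)/x\to1$. ∎

*Remark 5.1.* We have no closed form for $I$, and we do not prove that it is convex on $(0,x_*)$. Nor have we compared it with the replica formulas of [8].

## 6. Examples of LDPs with outliers

### 6.1. A universal model: uniform costs

For costs uniform on $[0,1]$, we have $\varphi(t)=-\log(1-t)\ge t$. The rate function is therefore $I$, on the whole line. Although the costs are bounded, the upper tail has the same exponential rate as for exponential costs. The reason is that a column outlier of size $y$ can be replaced by $K$ outliers of size $y/K$, whose total cost $K\varphi(y/K)$ tends to $y$.

### 6.2. A non-convex model: Pareto costs

Let $\mathbb P(c_{11}>t)=1/(1+t)$, so that the costs have infinite mean. The function $\varphi(t)=\log(1+t)$ is concave, hence subadditive. So $J=\varphi$, and a single outlier is optimal:
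$$I_F(x)=\min_{y\ge0}\{I(x-y)+\log(1+y)\}.$$
This function agrees with $I$ up to a threshold above $\pi^2/6$. It tends to infinity and is $o(x)$, so it is not convex. The same conclusion holds whenever $\theta=0$.

## Appendix A. Proof of Lemma 3.1

A Dyck path crosses each level as often upwards as downwards. Hence
$$\prod_lh_l=\prod_{k=1}^{2n}\max(z_{k-1},z_k)^{1/2}.$$
Let $\hat\gamma_\omega$ equal $\max(z_{k-1},z_k)/n$ on $((k-1)/n,k/n]$, so that $\gamma_\omega\le\hat\gamma_\omega\le\gamma_\omega+1/n$. Set
$$V(\gamma)=\int_0^2\log\frac{2-s+\gamma}{2}\,ds .$$
This functional is continuous on $\mathcal G$ by dominated convergence. The function $(2-s+\gamma_\omega)/2$ is nonincreasing, equals $(n-q_k)/n$ at $s=k/n$, and equals $2-s$ on the last step. A comparison of sums with integrals and Stirling's formula turn (2.2) into
$$\frac1n\log\mathsf p_n(\omega)=-1+\frac12\int_0^2\log\hat\gamma_\omega\,ds-V(\gamma_\omega)+o(1),\tag{A.1}$$
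uniformly in $\omega$.

*Proof of (a).* By Mogulskii's theorem [3, Theorem 5.1.2], the rescaled simple random walk on $[0,2]$ satisfies the LDP in the uniform norm, with rate $\int_0^2(\kappa(\gamma')+\log2)\,ds$. There are $4^n$ walks in all. Therefore
$$\lim_{\delta\to0}\limsup_n\frac1n\log\#\{\omega:\|\gamma_\omega-\gamma\|<\delta\}\le-\int_0^2\kappa(\gamma')\,ds .$$
For these paths, $\hat\gamma_\omega\le\gamma+2\delta$ when $n$ is large. Insert this bound in (A.1) and let $\delta\to0$, using monotone convergence.

*Proof of (b).* We may assume that $\mathcal S(\gamma)<\infty$. Let $\tau(s)=\min(s,2-s)$ and $\gamma^\varepsilon=\min(\gamma+\varepsilon,\tau)$. As $\varepsilon\downarrow0$, the functions $\gamma^\varepsilon$ decrease uniformly to $\gamma$, and their derivatives converge to $\gamma'$ almost everywhere. Hence $\mathcal S(\gamma^\varepsilon)\to\mathcal S(\gamma)$.

It is thus enough to treat a path $\gamma$ which equals $\tau$ on $[0,\varepsilon]\cup[2-\varepsilon,2]$ and is at least $\varepsilon$ in between. Take a subdivision $\varepsilon=s_0<\dots<s_v=2-\varepsilon$ of mesh $\delta'<\min(\varepsilon,\delta)/4$. Consider the walks that satisfy
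$$p_k=\big\lfloor(k+n\gamma(k/n))/2\big\rfloor$$
for $k\le\lfloor ns_0\rfloor$, for $k\ge\lceil ns_v\rceil$, and for $k=\lfloor ns_i\rfloor$ with $0<i<v$. These constraints are compatible, because $(s+\gamma(s))/2$ is nondecreasing and $1$-Lipschitz.

After rescaling, such walks stay within $2\delta'+o(1)$ of $\gamma$, and they agree with $\tau$ near both ends. So they are Dyck paths, they end with $\lfloor\varepsilon n\rfloor$ down steps, and
$$\int_0^2\log\hat\gamma_\omega\,ds\ge\int_0^2\log\gamma\,ds-O(\delta'/\varepsilon)-o(1).$$
Their number is a product of binomial coefficients. By Stirling's formula and Jensen's inequality on each interval, it is at least
$$\exp\Big(-n\int_0^2\kappa(\gamma')\,ds-o(n)\Big).$$
Combine this with (A.1) and let $\delta'\to0$. ∎
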